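\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{\Large{\bf On centralizer algebras of finite groups and semisimple Hopf algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies which diagram algebras can be centralizer algebras of a finite group or a finite quantum group. We prove a family of linear inequalities for the dimensions of the centralizer algebras of an irreducible representation. They hold for every finite group, every semisimple Hopf algebra over $\C$ and, more generally, every weakly integral fusion category. The symmetric group algebras violate them in degree $8$ and the Brauer algebras violate them in degree $18$. For groups, this proves Larsen's conjecture, with these degrees in place of $4$, without the classification of finite simple groups. In particular, no finite subgroup of $U(n)$, $n\geq 2$, is a unitary $8$-design. Finally, we show that every limit distribution of irreducible characters of finite groups is a countable mixture of distributions coming from closed subgroups of tori, as happens for the complex reflection groups $G(r,p,n)$.
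\end{abstract}

\section{Introduction}\label{int}

Let $V=\C^n$. For $n\geq k$, Schur-Weyl duality identifies the centralizer algebra of the unitary group $U(n)$ on $V^{\otimes k}$ with the group algebra of the symmetric group $S_k$, of dimension $k!$. For the orthogonal and symplectic groups of large rank, the centralizer algebra is a Brauer algebra \cite{B37}, of dimension $(2k-1)!!=1\cdot 3\cdots(2k-1)$.

Jones \cite{J94} found a duality of the same kind for a finite group, namely between $S_n$ and the partition algebra. Tanabe \cite{T97} described the centralizer algebras of the complex reflection groups $G(r,p,n)$, and Mishra and Srivastava \cite{MS18} developed the representation theory of the corresponding Tanabe algebras. Thus, for every $k$, the partition algebra and the Tanabe algebras are centralizer algebras of finite groups. It is natural to ask whether the two older families share this property, that is, whether a finite group can imitate a classical group on $V^{\otimes k}$.

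Larsen conjectured that, apart from small cases, this is already impossible for $k=4$; see Katz \cite{K04}, where the question arises in the computation of monodromy groups. Guralnick and Tiep \cite{GT05} proved the conjecture for $n\geq5$, with the single exception of the group $2.J_2$ in dimension $6$. Bannai, Navarro, Rizo and Tiep \cite{BNRT20} then classified the finite groups which are unitary $t$-designs for $t\geq 2$. Both works depend on the classification of finite simple groups. To our knowledge, no bound on $k$ independent of $n$ has been obtained without it. The question makes equal sense for semisimple Hopf algebras, for which no such classification is available.

In this paper, we give an arithmetic obstruction which applies to groups and Hopf algebras alike. Write $d_k$ for the dimension of the $k$-th centralizer algebra (Definition \ref{dk}). We prove the following.
\begin{enumerate}[(a)]
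\item For a simple object of a weakly integral fusion category:
 \begin{enumerate}[(i)]
 \item The numbers $d_k$ satisfy a family of linear inequalities (Theorem \ref{ineq}), one of which is
 $$d_8-40d_7+640d_6-5248d_5+23520d_4-56960d_3+69376d_2\geq 31289.$$
 \item It is impossible that $d_k=k!$ for all $k\leq 8$, or that $d_k=(2k-1)!!$ for all $k\leq 18$ (Theorem \ref{main}).
 \end{enumerate}
\item For groups:
 \begin{enumerate}[(i)]
 \item Larsen's conjecture holds with a larger absolute constant in place of $4$, by a proof which uses no classification of simple groups (Theorem \ref{larsen}).
 \item Every limit distribution of characters of bounded norm of finite groups is a countable mixture of explicit distributions attached to closed subgroups of tori (Theorem \ref{limit}).
 \end{enumerate}
\end{enumerate}

The statement in (b)(i) follows from \cite{GT05}, with a better constant; what is new there is the proof. Our method does not reach the degree $k=4$, and we do not know the least degrees for which (a)(ii) holds. The hypothesis of weak integrality cannot be removed (Remark \ref{qg}).

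The idea we start from is due to Thompson \cite[Problem 3.15]{I76}. He used a theorem of Siegel \cite{S45} to show that an irreducible character of a finite group is zero or a root of unity on more than a third of the group. The trace on a classical group has no atoms, and finitely many moments suffice to detect the difference, by the classical bound of Chebyshev and Markov for the mass of an atom. The passage to fusion categories uses Ostrik's description of formal codegrees \cite{O15}. Related Galois arguments were used by Burciu \cite{Bu23} to extend Burnside's vanishing theorem to categories with commutative Grothendieck ring, and by Calegari, Morrison and Snyder \cite{CMS11} to restrict dimensions in fusion categories.

Section \ref{pre} collects the results that we quote. In Section \ref{sm}, we attach a measure to a simple object and derive the inequalities. Section \ref{sb} applies them to symmetric group algebras and Brauer algebras, and Section \ref{lc} to subgroups of the classical groups. Limit distributions are the subject of Section \ref{ld}.

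{\bf Conventions:}
\begin{enumerate}[(i)]
\item Representations, Hopf algebras and categories are over $\C$.
\item For a measure $\mu$ and a point $a$, we abbreviate $\mu(\{a\})$ to $\mu(a)$.
\item The unit circle is denoted by $\T$, and $Sp(n)$, for even $n$, is the compact symplectic subgroup of $U(n)$.
\end{enumerate}

\section{Preliminaries}\label{pre}
We recall here the facts about fusion categories, centralizer algebras and algebraic integers on which the proofs rest.

\subsection{Fusion categories}\label{fc}
Let $\cC$ be a fusion category and let $K$ be its Grothendieck ring. The classes of the simple objects form a $\Z$-basis of $K$, and duality gives an anti-involution $x\mapsto x^*$. Let $\tau(x)$ be the coefficient of the unit object in $x$. Then $K\otimes\C$ is a finite dimensional $C^*$-algebra with faithful trace $\tau$. Hence there are unique positive numbers $f_E$, called the {\em formal codegrees}, such that
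\begin{equation}\label{codeg}
\tau=\sum_E \frac{1}{f_E}\Tr_E,
\end{equation}
where $E$ runs over the irreducible representations of $K\otimes\C$.

The category $\cC$ is {\em weakly integral} if its Frobenius-Perron dimension is an integer. The category of representations of a finite group $G$, or of a semisimple Hopf algebra $H$, is weakly integral, since its dimension is $|G|$ or $\dim H$ respectively.

\begin{thm}\label{known}
Let $\cC$ be a weakly integral fusion category. Let $F$ be the forgetful functor from the Drinfeld center of $\cC$ to $\cC$, and let $I$ be its adjoint.
\begin{enumerate}[(a)]
\item {\em\cite[Propositions 8.23, 8.24]{ENO05}} The category $\cC$ has a spherical structure for which the dimensions are the Frobenius-Perron dimensions.
\item {\em\cite[Proposition 8.27]{ENO05}} If $Y$ is simple, then every summand of $Y\otimes Y^*$ has integer dimension.
\item {\em\cite[Proposition 5.4]{ENO05}} We have $F(I(\mathbf 1))\cong\bigoplus_Y Y\otimes Y^*$, where $Y$ runs over the simple objects.
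\item {\em\cite[Theorem 2.13]{O15}} For each $E$, there is a simple summand $Z_E$ of $I(\mathbf 1)$ with $f_E=\dim\cC/\dim Z_E$.
\end{enumerate}
\end{thm}

\begin{cor}\label{rat}
The formal codegrees of a weakly integral fusion category are rational.
\end{cor}
\begin{proof}
By parts (a), (b) and (c), both $\dim\cC$ and $\dim Z_E=\dim F(Z_E)$ are integers. Now apply part (d).
\end{proof}

\begin{remark}\label{grp}
For the representations of a finite group $G$, Theorem \ref{known} is not needed. The representations $E$ are the evaluations of characters at conjugacy classes, and (\ref{codeg}) shows that the $f_E$ are the orders of the centralizers of elements of $G$.
\end{remark}

\subsection{Centralizer algebras}\label{ca}
\begin{definition}\label{dk}
For an object $X$, the $k$-th centralizer algebra of $X$ is the endomorphism algebra of the alternating product $X\otimes X^*\otimes X\otimes\cdots$ with $k$ factors. Its dimension is denoted by $d_k(X)$.
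\end{definition}

If $x\in K$ is the class of $X$, then
\begin{equation}\label{mom}
d_k(X)=\tau\big((xx^*)^k\big).
\end{equation}
When $K$ is commutative or $X$ is self-dual, this equals $\dim\End(X^{\otimes k})$. For a representation $V$ of a compact group $G$ with character $\chi$, we likewise put
$$d_k(G)=\dim\End_G(V^{\otimes k})=\int_G|\chi(g)|^{2k}\,dg.$$

By Schur-Weyl duality, $d_k(U(n))$ is the sum of the squares of the degrees of the irreducible $S_k$-modules whose Young diagrams have at most $n$ rows. It equals $k!$ for $n\geq k$. We have $d_k(O(n))=(2k-1)!!$ for $n\geq k$, and $d_k(Sp(n))=(2k-1)!!$ for $n\geq 2k$.

\subsection{Algebraic integers}
An algebraic integer is {\em totally positive} if all its conjugates are positive real numbers.

\begin{thm}[Siegel \cite{S45}]\label{siegel}
If $\alpha\neq1$ is a totally positive algebraic integer, then the mean of the conjugates of $\alpha$ is at least $\frac32$.
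\end{thm}

For a cyclotomic integer $\beta$, let $M(\beta)$ be the mean of $|\beta'|^2$ over the conjugates $\beta'$ of $\beta$. The inequality between the arithmetic and geometric means gives $M(\beta)\geq1$ for $\beta\neq0$.

\section{Spectral measure of a simple object}\label{sm}
In this section, $X$ is a simple object of a weakly integral fusion category, and $x\in K$ is its class.

\begin{definition}
Let $m_E(\alpha)$ be the multiplicity of $\alpha$ as an eigenvalue of $xx^*$ on $E$. The spectral measure $\mu_X$ is the finitely supported measure given by
$$\mu_X(\alpha)=\sum_E\frac{m_E(\alpha)}{f_E}.$$
\end{definition}

For an irreducible character $\chi$ of a finite group, this is the distribution of $|\chi(g)|^2$, with $g$ chosen uniformly.

\begin{lemma}\label{gal}
\begin{enumerate}[(a)]
\item The measure $\mu_X$ is a probability measure on $[0,\infty)$ whose $k$-th moment is $d_k(X)$. In particular, its mean is $1$.
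\item Its support consists of algebraic integers, and conjugate algebraic integers have the same mass.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}[(a)]
\item The element $xx^*$ is positive in a $C^*$-algebra, so its eigenvalues are nonnegative. The moments are given by (\ref{codeg}) and (\ref{mom}). We have $d_0(X)=1$, and $d_1(X)=1$ because $X$ is simple.
\item The ring $K$ is a finitely generated $\Z$-module, so the eigenvalues are algebraic integers. Let $\sigma$ be a field automorphism of $\C$. Applying $\sigma$ to the matrices of the elements of $K$ gives a permutation $E\mapsto E^\sigma$ of the irreducible representations, with
$$\Tr_{E^\sigma}=\sigma\circ\Tr_E \mbox{ on } K \quad\mbox{and}\quad m_{E^\sigma}(\sigma(\alpha))=m_E(\alpha).$$
Since $\tau$ takes integer values on $K$, uniqueness in (\ref{codeg}) gives $f_{E^\sigma}=\sigma(f_E)$. This equals $f_E$ by Corollary \ref{rat}. Hence $\mu_X(\sigma(\alpha))=\mu_X(\alpha)$. \qedhere
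\end{enumerate}
\end{proof}

For groups, the next lemma is the computation in Thompson's argument.

\begin{lemma}\label{atoms}
We have $3\mu_X(0)+\mu_X(1)\geq1$.
\end{lemma}
\begin{proof}
By Lemma \ref{gal}, the support of $\mu_X$ outside $\{0,1\}$ is a union of complete sets of conjugates of totally positive algebraic integers, and $\mu_X$ is uniform on each of these sets. Theorem \ref{siegel} gives
$$1=\int y\,d\mu_X(y)\geq\mu_X(1)+\frac32\big(1-\mu_X(0)-\mu_X(1)\big),$$
which is the required inequality.
\end{proof}

\begin{thm}\label{ineq}
Let $X$ be a simple object of a weakly integral fusion category, and put $d_k=d_k(X)$.
\begin{enumerate}[(a)]
\item If $P(y)=\sum_kc_ky^k$ is a real polynomial which is nonnegative on $[0,\infty)$, then
$$\sum_kc_kd_k\geq\min\left\{\frac{P(0)}{3},\,P(1)\right\}.$$
\item In particular,
\begin{equation}\label{eight}
d_8-40d_7+640d_6-5248d_5+23520d_4-56960d_3+69376d_2\geq 31289.
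\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
\begin{enumerate}[(a)]
\item Let $c\geq0$ be the minimum on the right. By Lemmas \ref{gal} and \ref{atoms},
$$\sum_kc_kd_k=\int P\,d\mu_X\geq P(0)\mu_X(0)+P(1)\mu_X(1)\geq c\big(3\mu_X(0)+\mu_X(1)\big)\geq c.$$
\item Take
\begin{align*}
P(y)&=(y^4-20y^3+120y^2-224y+80)^2\\
&=y^8-40y^7+640y^6-5248y^5+23520y^4\\
&\qquad-56960y^3+69376y^2-35840y+6400.
\end{align*}
Then $P(1)=43^2=1849$ and $P(0)/3>1849$. Since $d_0=d_1=1$, part (a) shows that the left side of (\ref{eight}) is at least $1849+35840-6400=31289$. \qedhere
\end{enumerate}
\end{proof}

\begin{example}
Equality holds in (\ref{eight}) for a one-dimensional representation. For the binary icosahedral group in $SU(2)$, the numbers $d_2,\ldots,d_8$ are $2,5,14,42,133,442,1534$, and the left side is $31790$. In this case $\mu_X(0)=\frac14$ and $\mu_X(1)=\frac13$.
\end{example}

We also record a version which needs no choice of polynomial.

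\begin{cor}\label{soft}
Let $\nu$ be a probability measure on $[0,\infty)$ which is determined by its moments and satisfies $3\nu(0)+\nu(1)<1$. Then there is an integer $t$ such that no simple object $X$ of a weakly integral fusion category has $d_k(X)=\int y^k\,d\nu(y)$ for all $k\leq t$.
\end{cor}
\begin{proof}
Suppose that such an object $X_t$ exists for every $t$. By the method of moments, $\mu_{X_t}$ converges weakly to $\nu$. Points are closed sets, so $\nu(a)\geq\limsup_t\mu_{X_t}(a)$ for every $a$. This contradicts Lemma \ref{atoms}.
\end{proof}

\section{Symmetric group algebras and Brauer algebras}\label{sb}

\begin{thm}\label{main}
Let $X$ be an object of a weakly integral fusion category, for instance a representation of a finite group or of a semisimple Hopf algebra.
\begin{enumerate}[(a)]
\item We have $d_k(X)\neq k!$ for some $1\leq k\leq8$.
\item We have $d_k(X)\neq(2k-1)!!$ for some $1\leq k\leq18$.
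\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $d_1(X)=1$, so that $X$ is simple.
\begin{enumerate}[(a)]
\item For $d_k=k!$, the left side of (\ref{eight}) is
$$40320-201600+460800-629760+564480-341760+138752=31232,$$
which is less than $31289$.

\item Let $\nu$ be the distribution of the square of a standard real Gaussian variable. Its $k$-th moment is $(2k-1)!!$. By Theorem \ref{ineq}(a), it is enough to find a real polynomial $Q$ of degree $9$ such that
\begin{equation}\label{cert}
\int Q^2\,d\nu<60,\qquad Q(0)^2>180,\qquad Q(1)^2>60.
\end{equation}

The Hermite polynomials are defined by $H_0=1$, $H_1(u)=u$ and
$$H_{l+1}(u)=uH_l(u)-lH_{l-1}(u).$$
They are orthogonal for the standard Gaussian measure, and $H_l$ has squared norm $l!$. Define polynomials $P_j$ of degree $j$ and numbers $a_j$ by
$$P_j(u^2)=\frac{(-1)^jH_{2j}(u)}{2^jj!},\qquad a_j=\frac{1}{4^j}\binom{2j}{j}.$$
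The $P_j$ are orthogonal for $\nu$. Since $H_{2j}(0)=(-1)^j(2j-1)!!$, we have
$$\int P_j^2\,d\nu=P_j(0)=a_j.$$
Put
$$Q=2P_0+3P_1+5(P_2+P_3+\cdots+P_9).$$
The identity $a_0+\cdots+a_m=(2m+1)a_m$ shows that
$$A:=a_2+\cdots+a_9=\frac{19\cdot48620}{262144}-\frac32$$
lies between $2.02$ and $2.03$. Therefore
$$\int Q^2\,d\nu=4+\frac92+25A<59.25,\qquad Q(0)=2+\frac32+5A>13.6.$$
This gives the first two inequalities in (\ref{cert}).

We have $P_0(1)=1$ and $P_1(1)=0$. The recurrence gives the remaining values, where the last column is rounded down.
$$\begin{array}{c|r|r|c}
j&H_{2j}(1)&2^jj!&-P_j(1)\\ \hline
2&-2&8&0.250\\
3&16&48&0.333\\
4&-132&384&0.343\\
5&1216&3840&0.316\\
6&-12440&46080&0.269\\
7&138048&645120&0.213\\
8&-1601264&10321920&0.155\\
9&18108928&185794560&0.097
\end{array}$$
The last column has sum $1.976$. Thus $Q(1)\leq2-5(1.976)=-7.88$, which gives the third inequality. \qedhere
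\end{enumerate}
\end{proof}

\begin{remark}\label{qg}
Let $X$ be the vector representation in the fusion category of $SU(N)$ at level $l$. For $k<N$ and $k\leq l$, the algebra $\End(X^{\otimes k})$ is a Hecke algebra of dimension $k!$ {\em\cite{W88}}. So no analogue of Theorem \ref{main}(a), in any degree, holds for all fusion categories.
\end{remark}

\section{Subgroups of the classical groups}\label{lc}
By Remark \ref{grp}, the results above require no category theory when they are applied to finite groups. The reduction to finite groups in the next proof is known as Larsen's alternative \cite{K04}.

\begin{thm}\label{larsen}
Let $V=\C^n$.
\begin{enumerate}[(a)]
\item Let $n\geq2$ and let $G$ be a closed subgroup of $U(n)$ such that $\End_G(V^{\otimes8})=\End_{U(n)}(V^{\otimes8})$. Then $G$ contains $SU(n)$. In particular, no finite subgroup of $U(n)$ is a unitary $8$-design.
\item There is an absolute constant $t$ with the following property. Let $L$ be $O(n)$ with $n\geq3$, or $Sp(n)$, and let $G$ be a closed subgroup of $L$ such that $\End_G(V^{\otimes t})=\End_L(V^{\otimes t})$. Then $G$ contains the identity component of $L$. For $O(n)$ with $n\geq18$ and for $Sp(n)$ with $n\geq36$, one can take $t=18$.
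\end{enumerate}
\end{thm}
\begin{proof}
An operator $T$ commutes with a group if and only if $T\otimes\mathrm{id}_V$ does. So equality of the centralizer algebras in one degree implies equality in all lower degrees.
\begin{enumerate}[(a)]
\item Let $G'=(\T G)\cap SU(n)$, where $\T$ is the group of scalars. This group has the same centralizer algebras as $G$. Since $d_2(G')=2$, the summand $\mathfrak{sl}_n(\C)$ of $V\otimes V^*$ is an irreducible $G'$-module. The complexified Lie algebra of $G'$ is a submodule of it. Hence either $G'=SU(n)$ or $G'$ is finite. In the first case, $G$ contains the commutator subgroup of $\T G=U(n)$, which is $SU(n)$.

Suppose that $G'$ is finite. For $n\geq8$, this contradicts Theorem \ref{main}(a). For $3\leq n\leq7$, we have $d_2=2$ and $d_3=6$, and the formula of Section \ref{ca} gives the following values.
$$\begin{array}{c|rrrrr|c}
n&d_4&d_5&d_6&d_7&d_8&\mbox{left side of (\ref{eight})}\\ \hline
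3&23&103&513&2761&15767&31055\\
4&24&119&694&4582&33324&31164\\
5&24&120&719&5003&39429&31181\\
6&24&120&720&5039&40270&31222\\
7&24&120&720&5040&40319&31231
\end{array}$$
Each row contradicts (\ref{eight}). For $n=2$, the image of $G'$ in $SO(3)$ is cyclic, dihedral or polyhedral, so it fixes a nonzero spherical harmonic of some degree between $1$ and $6$. Thus $d_6(G')>d_6(U(2))$, again a contradiction.

\item The complexified Lie algebra of $L$ is an irreducible summand of the $L$-module $V^{\otimes2}$. If $t\geq2$, it remains irreducible for $G$. So either $G$ contains the identity component of $L$ or $G$ is finite. In the stated ranges of $n$, Theorem \ref{main}(b) excludes finite groups for $t=18$.

Only finitely many groups $L$ remain. On each connected component of such a group, $|\Tr(g)|^2$ is a nonconstant real analytic function. Its distribution therefore has no atoms, and it is determined by its moments because its support is compact. Corollary \ref{soft} gives a value of $t$ for each of these groups, and we take the largest of all the values obtained. \qedhere
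\end{enumerate}
\end{proof}

\section{Limit distributions of characters}\label{ld}
The {\em distribution} of a character $\chi$ of a finite group $G$ is the law of $\chi(g)$ for uniform $g\in G$. We begin with the groups whose centralizer algebras are the Tanabe algebras.

\begin{example}\label{tan}
Fix $r\geq2$ and a divisor $p$ of $r$. The trace of an element of $G(r,p,n)$ is a sum of $r$-th roots of unity, one for each fixed point of the underlying permutation. Unless this permutation is the identity, these roots of unity are independent and uniform. So, as $n\to\infty$, the distribution of the reflection character tends to
$$\sum_{s\geq0}\frac{e^{-1}}{s!}\,\rho_{r,s},$$
where $\rho_{r,s}$ is the law of a sum of $s$ independent uniform $r$-th roots of unity. This is a compound Poisson distribution.
\end{example}

We show that a decomposition of this kind exists for all sequences of finite groups.

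\begin{definition}
For $s\geq0$, let $\cL_s$ be the set of subgroups $\Lambda\subseteq\Z^s$ such that the torsion subgroup of $\Z^s/\Lambda$ is cyclic. For $\Lambda\in\cL_s$, the group
$$H_\Lambda=\{z\in\T^s\mid z_1^{a_1}\cdots z_s^{a_s}=1\mbox{ for all }a\in\Lambda\}$$
has a cyclic group of components. Let $\eta_\Lambda$ be the normalized restriction of its Haar measure to the union of those components which generate the group of components. Let $\rho_\Lambda$ be the image of $\eta_\Lambda$ under $z\mapsto z_1+\cdots+z_s$.
\end{definition}

We give $\cL_s$ the topology of pointwise convergence of indicator functions on $\Z^s$.

\begin{lemma}\label{cpt}
The space $\cL_s$ is countable and compact, and $\Lambda\mapsto\rho_\Lambda$ is continuous for weak convergence.
\end{lemma}
\begin{proof}
Subgroups of $\Z^s$ are finitely generated, so there are countably many. Every sequence in $\cL_s$ has a subsequence $\Lambda_i$ which converges pointwise to a subgroup $\Lambda$. For large $i$, we have $\Lambda\subseteq\Lambda_i$, and the finite torsion subgroup of $\Z^s/\Lambda$ maps injectively to $\Z^s/\Lambda_i$. Hence $\Lambda\in\cL_s$, which proves compactness.

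Let $a\in\Z^s$ have order $l$ in $\Z^s/\Lambda$. If $l$ is infinite, then the character $a$ is nontrivial on the identity component of $H_\Lambda$, and the Fourier coefficient of $\eta_\Lambda$ at $a$ is zero. If $l$ is finite, this coefficient is the mean of the primitive $l$-th roots of unity. Its absolute value is then at most $1/\varphi(l)$, where $\varphi$ is Euler's function, and so it tends to zero as $l\to\infty$. When $\Lambda_i\to\Lambda$, the order of $a$ modulo $\Lambda_i$ is eventually $l$ if $l$ is finite, and tends to infinity otherwise. Thus all the Fourier coefficients converge, which proves continuity.
\end{proof}

The next lemma and its proof go back to Cassels \cite{C69}; a sharp form is due to Loxton \cite{L72}.

\begin{lemma}\label{cas}
For every $C\geq0$, there is an integer $s(C)$ such that every cyclotomic integer $\beta$ with $M(\beta)\leq C$ is a sum of at most $s(C)$ roots of unity.
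\end{lemma}
\begin{proof}
For $C<1$, we have $\beta=0$. Let $C\geq1$ and assume the statement for $C-\frac12$. Write $\zeta_N$ for a primitive $N$-th root of unity. Given $\beta\neq0$, multiply it by a root of unity so that $\beta\in\Z[\zeta_N]$ with $N$ as small as possible. Choose $q_0>2C$ such that $(q-1)C/(q-2C)\leq C+\frac12$ for all $q\geq q_0$.

\noindent{\it Case (i)}: $q^2$ divides $N$ for some prime $q$. Write $\beta=\sum_{j=0}^{q-1}\alpha_j\zeta_N^j$ with $\alpha_j\in\Z[\zeta_{N/q}]$. The trace of $\zeta_N^j$ down to $\Q(\zeta_{N/q})$ is zero unless $q$ divides $j$. Hence $M(\beta)=\sum_jM(\alpha_j)$. At most $C$ of the $\alpha_j$ are nonzero, and at least two are, by minimality of $N$. So $M(\alpha_j)\leq C-1$ for all $j$, and the induction hypothesis applies to them.

\noindent{\it Case (ii)}: $N$ is squarefree and has a prime factor $q\geq q_0$. Write $\beta=\sum_{j=0}^{q-1}\alpha_j\zeta_q^j$ with $\alpha_j\in\Z[\zeta_{N/q}]$. The mean of the primitive $q$-th roots of unity is $-1/(q-1)$, so
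\begin{equation}\label{pairs}
(q-1)M(\beta)=\sum_{i<j}M(\alpha_i-\alpha_j).
\end{equation}
Subtracting one element from all the $\alpha_j$ does not change $\beta$. We may thus assume that $0$ is a most frequent value. Let $b$ be the number of nonzero $\alpha_j$; minimality of $N$ gives $b\geq2$. Each $\alpha_i$ differs from at least $b$ of the others. So (\ref{pairs}) gives $qb/2\leq(q-1)C$, and $b\leq2C$. It also gives $(q-b)\sum_jM(\alpha_j)\leq(q-1)C$, and therefore $\sum_jM(\alpha_j)\leq C+\frac12$. Hence $M(\alpha_j)\leq C-\frac12$ for all $j$, and the induction hypothesis applies.

\noindent{\it Case (iii)}: $N$ is a product of distinct primes less than $q_0$. There are finitely many such $N$. For each of them, $M$ is a positive definite quadratic form on the lattice $\Z[\zeta_N]$, so there are finitely many possible $\beta$.
\end{proof}

\begin{thm}\label{limit}
Let $\chi_1,\chi_2,\ldots$ be characters of finite groups such that the norms $\langle\chi_i,\chi_i\rangle$ are bounded. Then their distributions have a weakly convergent subsequence, and every such limit $\rho$ has the form
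$$\rho=\sum_{s\geq0}\ \sum_{\Lambda\in\cL_s}w_\Lambda\rho_\Lambda,\qquad w_\Lambda\geq0,\quad\sum w_\Lambda=1.$$
If the $\chi_i$ are irreducible, then also $3\rho(0)+\rho(\T)\geq1$.
\end{thm}
\begin{proof}
Let $\rho_i$ be the distribution of $\chi_i$, and let $B$ bound the norms. For $l$ prime to the order of the group, $g\mapsto g^l$ is a bijection of the group which acts on character values as a Galois automorphism. So $\rho_i$ is a convex combination of uniform measures on sets of conjugates of cyclotomic integers $\beta$.

Write each such $\beta$ as a sum $z_1+\cdots+z_s$ of roots of unity with $s$ minimal. Let $\Lambda$ be the annihilator of $z=(z_1,\ldots,z_s)$ in $\Z^s$. Then $H_\Lambda$ is the finite cyclic group generated by $z$, and its generators are the Galois conjugates of $z$. Hence the uniform measure on the conjugates of $\beta$ is $\rho_\Lambda$. We obtain
$$\rho_i=\int\rho_\Lambda\,dw_i(\Lambda)$$
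for a probability measure $w_i$ on the disjoint union $\cL$ of the spaces $\cL_s$.

The average of $M(\beta)$ in this convex combination is $\langle\chi_i,\chi_i\rangle\leq B$. By Markov's inequality and Lemma \ref{cas}, the measure $w_i$ has mass at most $B/C$ outside $\cL_0\cup\cdots\cup\cL_{s(C)}$, for every $C>0$. This set is compact by Lemma \ref{cpt}. So the sequence $w_i$ is tight, and each of its subsequences has a further subsequence converging to a probability measure $w$ on $\cL$. Since $\Lambda\mapsto\rho_\Lambda$ is continuous, the corresponding $\rho_i$ converge to $\int\rho_\Lambda\,dw(\Lambda)$. This integral is a sum because $\cL$ is countable.

If $\chi_i$ is irreducible, Lemma \ref{atoms} says that $3\rho_i(0)+\rho_i(\T)\geq1$. The inequality passes to the limit because $\{0\}$ and $\T$ are closed.
\end{proof}

The Gaussian limits for the classical groups and the limits in Example \ref{tan} are all infinitely divisible. Only the second type can come from irreducible characters of finite groups.

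\begin{cor}
If a weak limit $\rho$ of distributions of irreducible characters of finite groups is infinitely divisible, then it is a translate of a compound Poisson distribution, possibly of rate zero.
\end{cor}
\begin{proof}
By Theorem \ref{limit}, either $\rho(0)>0$ or $\rho(\T)=1$. An infinitely divisible distribution with an atom has no Gaussian part and has finite L\'evy measure \cite[Theorem 27.4]{Sa99}. One with bounded support is a point mass \cite[Corollary 24.4]{Sa99}. The result follows in both cases.
\end{proof}

\begin{thebibliography}{BNRT20}

\bibitem[BNRT20]{BNRT20} E. Bannai, G. Navarro, N. Rizo and P. H. Tiep. Unitary $t$-groups. {\em J. Math. Soc. Japan}, 72:909--921, 2020.

\bibitem[Bra37]{B37} R. Brauer. On algebras which are connected with the semisimple continuous groups. {\em Ann. of Math.}, 38:857--872, 1937.

\bibitem[Bur23]{Bu23} S. Burciu. On the Galois symmetries for the character table of an integral fusion category. {\em J. Algebra Appl.}, 22, 2023.

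\bibitem[CMS11]{CMS11} F. Calegari, S. Morrison and N. Snyder. Cyclotomic integers, fusion categories, and subfactors. {\em Comm. Math. Phys.}, 303:845--896, 2011.

\bibitem[Cas69]{C69} J. W. S. Cassels. On a conjecture of R. M. Robinson about sums of roots of unity. {\em J. Reine Angew. Math.}, 238:112--131, 1969.

\bibitem[ENO05]{ENO05} P. Etingof, D. Nikshych and V. Ostrik. On fusion categories. {\em Ann. of Math.}, 162:581--642, 2005.

\bibitem[GT05]{GT05} R. M. Guralnick and P. H. Tiep. Decompositions of small tensor powers and Larsen's conjecture. {\em Represent. Theory}, 9:138--208, 2005.

\bibitem[Isa76]{I76} I. M. Isaacs. {\em Character Theory of Finite Groups}. Academic Press, 1976.

\bibitem[Jon94]{J94} V. F. R. Jones. The Potts model and the symmetric group. In {\em Subfactors (Kyuzeso, 1993)}, pages 259--267. World Scientific, 1994.

\bibitem[Kat04]{K04} N. M. Katz. Larsen's alternative, moments, and the monodromy of Lefschetz pencils. In {\em Contributions to Automorphic Forms, Geometry, and Number Theory}, pages 521--560. Johns Hopkins University Press, 2004.

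\bibitem[Lox72]{L72} J. H. Loxton. On the maximum modulus of cyclotomic integers. {\em Acta Arith.}, 22:69--85, 1972.

\bibitem[MS18]{MS18} A. Mishra and S. Srivastava. On representation theory of partition algebras for complex reflection groups. arXiv preprint, December 2018.

\bibitem[Ost15]{O15} V. Ostrik. Pivotal fusion categories of rank 3. {\em Mosc. Math. J.}, 15:373--396, 2015.

\bibitem[Sat99]{Sa99} K. Sato. {\em L\'evy Processes and Infinitely Divisible Distributions}. Cambridge University Press, 1999.

\bibitem[Sie45]{S45} C. L. Siegel. The trace of totally positive and real algebraic integers. {\em Ann. of Math.}, 46:302--312, 1945.

\bibitem[Tan97]{T97} K. Tanabe. On the centralizer algebra of the unitary reflection group $G(m,p,n)$. {\em Nagoya Math. J.}, 148:113--126, 1997.

\bibitem[Wen88]{W88} H. Wenzl. Hecke algebras of type $A_n$ and subfactors. {\em Invent. Math.}, 92:349--383, 1988.

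\end{thebibliography}

\end{document}
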